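\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bc}{\mathbf c}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\br}[1]{\langle#1\rangle}

\begin{document}
\title[Multi-solitons for the 4D cubic wave equation]{Existence and nonexistence of multi-solitons for the focusing 4D cubic wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

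\begin{abstract}
We study the equation $\partial_t^2u-\Delta u=u^3$ on $\R^{1+4}$. For arbitrary non-degenerate stationary states and arbitrary distinct speeds, we prove that a solution converging in $\dot H^1\times L^2$ to the sum of the corresponding traveling waves exists if and only if an explicit linear balance condition holds. No rate of convergence is assumed. In particular, ground state $N$-solitons with fixed parameters never exist for $N=2,3$, and exist for suitable parameters for every $N\ge4$. For arbitrary distinct speeds, we also construct ground state multi-solitons whose scales decay like an explicit power of $\log t$.

The proofs split the solution into $N$ forced one-soliton solutions. Each is controlled by its own energy, and their coupling is controlled by dispersion.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
This paper concerns the energy-critical equation
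\begin{equation}\label{wave}
\Box u:=\partial_t^2u-\Delta u=u^3,\qquad (t,x)\in\R\times\R^4.
\end{equation}
A solution means a distributional solution such that $\vec u=(u,\partial_tu)$ is continuous with values in $\cH=\dot H^1\times L^2$. The solutions that we construct also belong to $L^\infty_{\rm loc}L^6$, hence to the usual Strichartz class.

Let $\Sigma$ be the set of nonzero $q\in\dot H^1$ with $-\Delta q=q^3$. It contains $W=(1+|x|^2/8)^{-1}$, and the dilates and translates of $\pm W$ are called \emph{ground states}. The set $\Sigma$ is invariant under the M\"obius group, generated by translations, orthogonal maps, the dilations $q^{[\rho]}=\rho^{-1}q(\cdot/\rho)$ and the Kelvin transform $|x|^{-2}q(x/|x|^2)$. As in \cite{DKM}, $q$ is \emph{non-degenerate} if the kernel $\cZ_q$ of $\cL_q=-\Delta-3q^2$ in $\dot H^1$ is the tangent space to the orbit of $q$. Ground states are non-degenerate, and sign-changing examples are given in \cite{MW}. The \emph{charge} of $q$ is
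\[
c(q)=\lim_{|x|\to\infty}|x|^2q(x)=\frac1{4\pi^2}\int q^3 .
\]
We call a non-degenerate $q$ \emph{resonant} if it is not $O(|x|^{-4})$ at infinity. By Lemma~\ref{family}, this means that $\cZ_q\not\subset L^2$.

Fix $N\ge2$ and distinct speeds $\ell_1,\dots,\ell_N\in\R^4$ with $|\ell_n|<1$. Let $\gamma_n=(1-|\ell_n|^2)^{-1/2}$, and let $B_n$ be the linear map that multiplies $\ell_n$ by $\gamma_n$ and fixes $\ell_n^\perp$. Set
\[
y_n=B_n(x-\ell_nt),\qquad \cS_n(t)q=\big(q(y_n),\,-\ell_n\cdot\nabla_x[q(y_n)]\big).
\]
For $q\in\Sigma$, this is a traveling wave of \eqref{wave}. Define the symmetric matrix $M$ by
\[
M_{nn}=0,\qquad M_{nm}=\frac1{\gamma_n^2\gamma_m^2(1-\ell_n\cdot\ell_m)^2-1}>0\quad(n\ne m).
\]

\begin{theorem}[Characterization of multi-solitons]\label{main}
Let $q_1,\dots,q_N\in\Sigma$ be non-degenerate and let $\bc=(c(q_n))_n$. There is a solution of \eqref{wave} on some interval $[T_0,\infty)$ such that
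\begin{equation}\label{conv}
\lim_{t\to\infty}\Big\|\vec u(t)-\sum_n\cS_n(t)q_n\Big\|_{\cH}=0
\end{equation}
if and only if
\begin{equation}\label{bal}
(M\bc)_n=0\quad\text{for every $n$ such that $q_n$ is resonant.}
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
{\rm(i)} If the $q_n$ are non-degenerate and $O(|x|^{-3})$, a solution satisfying \eqref{conv} exists for all distinct speeds.

{\rm(ii)} If the $q_n$ are ground states, no such solution exists when $N\in\{2,3\}$, or when all the $q_n$ have the same sign.

{\rm(iii)} For every $N\ge4$, there are ground states and speeds for which such a solution exists. For $N=4$, one may require either that $q_n=\pm W$ or that the speeds be collinear.
\end{corollary}

For positive ground states, the obstruction disappears if the scales may drift.

\begin{theorem}[Ground states with arbitrary speeds]\label{drift}
Let $\mu>0$ be the largest eigenvalue of $M$, and let $(a_n)$ be a corresponding eigenvector with positive entries. Set $\la_n(t)=a_n(\log t)^{-2\mu}$. There is a solution of \eqref{wave} on some interval $[T_0,\infty)$ such that
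\[
\lim_{t\to\infty}\Big\|\vec u(t)-\sum_n\cS_n(t)W^{[\la_n(t)]}\Big\|_{\cH}=0 .
\]
\end{theorem}

\begin{remark}
Yuan \cite[Theorem 1.1]{Y} proved existence for collinear speeds and $q_n=\pm Q$, where $Q\sim x_4|x|^{-4}$ is a particular non-degenerate state. This is a special case of Corollary~\ref{cor}(i). We do not try to optimize the rates of convergence.
\end{remark}

\begin{remark}
Following \cite{MM1}, it is conjectured in \cite[Remark 1.4]{Y} that ground state multi-solitons do not exist in dimension 4. Parts (ii) and (iii) decide this for each $N$ when speeds and scales are arbitrary. If one requires collinear speeds and equal scales simultaneously, Theorem~\ref{main} reduces the conjecture to the insolubility of the system $\sum_{m\ne n}\tau_m\sinh^{-2}(s_n-s_m)=0$, $1\le n\le N$, with $\tau_m=\pm1$ and distinct $s_m\in\R$. We do not settle this finite-dimensional question for $N\ge4$. Degenerate states are not treated either.
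\end{remark}

In dimension 5, multi-solitons were constructed by Martel and Merle for collinear speeds \cite{MM1} and later for all parameters \cite{MM2}. Their classification \cite{MM3} assumes a rate of convergence. In dimension 3, Kadar \cite{K} constructed ground state multi-solitons without radiation when the leading interaction cancels at each soliton, and conjectured a corresponding necessity statement. Condition \eqref{bal} is the four-dimensional counterpart of his condition. In dimension 4, Gu, Jendrej and Zhao \cite{GJZ} constructed bubbles concentrating at fixed symmetric points, driven by a logarithmically corrected scaling equation similar to Lemma~\ref{charge}. For distinct speeds in dimension 4, we know of no earlier result besides \cite{Y}.

Our splitting of the solution resembles the channel decompositions used for moving potentials; see \cite{C} for that setting. It replaces the localized energies of \cite{MM1,MM2,Y}. The logarithmic gain in Lemma~\ref{far}(i) comes from \cite{Y}, and the backward construction with a topological argument follows \cite{CMM,MM1}. Lemma~\ref{decay} adapts an idea of Killip and Visan \cite{KV}.

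Section~\ref{S2} collects elliptic, spectral and dispersive tools. Section~\ref{S3} describes the dynamics near a sum of solitons. Existence is proved in Section~\ref{S4}. Necessity and Corollary~\ref{cor} are proved in Section~\ref{S5}.

\subsection{Notation}
Time $t$ is always large. We write $A\lessapprox B$ if $A\ls(\log t)^CB$ for a fixed $C$. The $L^p(\R^4)$ norm is $\|\cdot\|_p$, and $\br x=(1+|x|^2)^{1/2}$. The Littlewood--Paley projections are $\Pi_\la$, $\la\in2^{\mathbb Z}$. We fix a smooth radial $\chi$ equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Set
\[
r_n=1+|x-\ell_nt|,\qquad r_*=\min_nr_n,\qquad \beta_n=\gamma_n\ell_n,\qquad D_n=\partial_t+\ell_n\cdot\nabla_x.
\]
When only one soliton is involved, we often drop its index and use the coordinates $(t,y)$. Then $\br{\cdot,\cdot}$ is the $L^2(dy)$ product, $D$ is the time derivative at fixed $y$, and
\begin{equation}\label{box}
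\Box=D^2-2\beta\cdot\nabla_yD-\Delta_y .
\end{equation}
In the coordinates $(\tau,y)$, where $\tau=t-\beta\cdot y$, we have $\partial_\tau=D$ and $\Box=\gamma^2\partial_\tau^2-\Delta_y$.

\section{Preliminaries}\label{S2}
\subsection{Transforms and asymptotic behavior}
\begin{lemma}\label{family}
Let $q$ be non-degenerate. There is a family $q_\theta$ of M\"obius transforms of $q$, smooth in $(\theta,x)$ for small $\theta$, such that $q_0=q$ and the functions $\phi_k=\partial_{\theta_k}q_\theta|_{\theta=0}$ form a basis of $\cZ_q$. For all $i,j\ge0$,
\begin{equation}\label{asy}
\big|\nabla_\theta^i\nabla_x^j\big(q_\theta-c(q_\theta)|x|^{-2}\big)\big|\ls|x|^{-3-j}\qquad(|x|\ge1).
\end{equation}
Moreover, $q$ is resonant if and only if $\nabla_\theta c(q_\theta)|_{\theta=0}\ne0$.
\end{lemma}
\begin{proof}
Exponentiate a subspace of the M\"obius Lie algebra that is mapped isomorphically onto $\cZ_q$. Both $q$ and its Kelvin transform $\tilde q$ lie in $\Sigma$, so they are smooth \cite{DKM}. Thus $\br x^2q$ lifts to a smooth function on $\mathbb S^4$, where the group acts smoothly. Hence $q_\theta(x)=|x|^{-2}\tilde q_\theta(x/|x|^2)$ with $\tilde q_\theta(x)$ smooth in $(\theta,x)$. Taylor's formula gives \eqref{asy}, with $c(q_\theta)=\tilde q_\theta(0)$.

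Apply the generators of the group to $\tilde q$ and evaluate at $0$. The dilation gives $\tilde q(0)$, the translations give $\nabla\tilde q(0)$, and the others give $0$. These numbers all vanish exactly when $q=O(|x|^{-4})$.
\end{proof}

\subsection{Spectral theory}
By \eqref{box}, the linearized flow around a traveling wave has generator $\mathcal A\vec a=(a_2,\,2\beta\cdot\nabla a_2-\cL_qa_1)$. It is skew for the form
\[
H(\vec a,\vec b)=\br{\cL_qa_1,b_1}+\br{a_2,b_2}.
\]
Let $\Upsilon_1,\dots,\Upsilon_J$ be an orthonormal eigenbasis of the negative space of $\cL_q$, with eigenvalues $-\gamma^2\nu_j^2$, $\nu_j>0$. By Agmon's estimate, $\Upsilon_j$ and its derivatives decay at any exponential rate less than $\gamma\nu_j$. The functions $e^{\pm\nu_j\tau}\Upsilon_j$ solve the linearized equation, and $|\beta|<\gamma$. Therefore
\[
\vec\Upsilon_j^\pm=(1,\pm\nu_j)\,e^{\mp\nu_j\beta\cdot y}\Upsilon_j
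\]
decays exponentially and satisfies $\mathcal A\vec\Upsilon_j^\pm=\pm\nu_j\vec\Upsilon_j^\pm$. The next lemma is known \cite{CM,Y}; we include a short proof.

\begin{lemma}[Coercivity]\label{coer}
If $\vec a\in\cH$ and $a_1$ is $\dot H^1$-orthogonal to $\cZ_q$, then
$\|\vec a\|_\cH^2\ls |H(\vec a,\vec a)|+\sum_{j,\pm}H(\vec a,\vec\Upsilon_j^\pm)^2$.
\end{lemma}
\begin{proof}
Let $V^\pm=\operatorname{Span}_j\vec\Upsilon_j^\pm$ and $V^0=\cZ_q\times\{0\}=\ker H$. These spaces are independent, since they correspond to different eigenvalues of $\mathcal A$. By skewness, $H$ vanishes on $V^+\times V^+$ and on $V^-\times V^-$.

Suppose that $\vec a$ is $H$-orthogonal to $V^+$ and $V^-$, and that $H(\vec a,\vec a)\le0$. Then $H\le0$ on $V^\pm+V^0+\R\vec a$. Since $H$ is positive definite on a subspace of codimension $J+\dim V^0$, we get $\vec a\in V^\pm+V^0$ for both signs. Hence $\vec a\in V^0$. So $H$ is positive definite under all the orthogonality conditions. It is a compact perturbation of the scalar product of $\cH$, and the estimate follows.
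\end{proof}

\subsection{Dispersive estimates}
Fix the exponents
\[
p_0=5.9,\qquad \frac1{p_1}=\frac12+\frac2{p_0},\qquad \sigma=3+\frac4{11}-\frac4{p_1},\qquad\alpha=1.04 .
\]
Then $p_1<6/5$, $0<\sigma<0.01$ and $\alpha<23/22$. At each time, set
\[
\|f\|_{X_n}=\|r_n^\alpha f\|_{11},\qquad \|f\|_{Y_n}=\big\|r_n^{6/5}(|\nabla f|+|f|/r_n)\big\|_{p_1}.
\]
H\"older's inequality gives
\begin{gather}
\|r^{3/5}f\|_{p_0}+\|r^{3/8}f\|_4+\|f\|_6+\|f\|_8\ls\|f\|_X,\label{emb}\\
\|r^{1/4}f_1f_2f_3\|_2\ls\|f_1\|_X\|f_2\|_X\min\big(\|f_3\|_{11},\|r^{-1/2}f_3\|_\infty\big).\label{prod}
\end{gather}
We use the advanced propagator
\[
\cG f(t)=\int_0^\infty\frac{\sin s|\nabla|}{|\nabla|}f(t+s)\,ds,
\]
and identities involving $\cG$ are understood after applying each $\Pi_\la$. By stationary phase, the kernel of $\Pi_\la e^{\pm is|\nabla|}|\nabla|^{-1}$ is bounded by a multiple of
\[
k_\la(s,x)=\la^3\br{\la s}^{-3/2}\br{\la(s-|x|)}^{-10}.
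\]
An additional smooth homogeneous multiplier of degree $j$ contributes a factor $\la^j$. In particular, $f$ may be replaced by $\la^{-j}\nabla^jf$ in bounds for $\Pi_\la\cG f$. Interpolation and Bernstein's inequality give
\begin{equation}\label{disp}
\int_0^\infty\Big\|\Pi_\la\frac{\sin s|\nabla|}{|\nabla|}f(t+s)\Big\|_{11}ds\ls\la^{1-\sigma}\sup_{s\ge t}\|\Pi_\la f(s)\|_{p_1},
\end{equation}
because the time decay exponent $3(1/p_1-1/2)$ exceeds $1$.

Suppose that each $\Pi_\la\Box v$ is bounded in $L^{p_1}$, and that $\vec v(t)$ is a finite sum of translates of fixed elements of $\cH$, up to $o(1)$ in $\cH$ as $t\to\infty$. Then
\begin{equation}\label{duh}
v=\cG\Box v .
\end{equation}
Indeed, in Duhamel's formula from time $S$, each frequency piece of the free wave tends to $0$ in $L^\infty$ as $S\to\infty$.

Light cones cross the soliton trajectories transversally. Given $(t,x)$, the function $s\mapsto s-|x-\ell_n(t+s)|$ is increasing and bi-Lipschitz, and vanishes at some $s_n\simeq|x-\ell_nt|$. Thus, for all $s\ge0$ and $x'\in\R^4$,
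\begin{equation}\label{trans}
\big|s-|x-x'|\big|+|x'-\ell_n(t+s)|\gtrsim|s-s_n| .
\end{equation}

\begin{lemma}\label{kernel}
Let $d=r_n-1$ or $d=r_*-1$. Let $0\le a\le3/2$, $1\le L\le\infty$ and $m_\la=\min(1+\la d,L)$. For a sphere $\Gamma\subset\R^4$, set $\omega_{\Gamma}=\br{\la\operatorname{dist}(\cdot,\Gamma)}^{-4}$. Then, uniformly in $L$,
\[
m_\la^a(t,x)\int_0^\infty\big(k_\la(s)*|f(t+s)|\big)(x)\,ds\ls\la^2\sup_{s\ge t}\sup_\Gamma\big\|\omega_\Gamma\, m_\la^a(s) f(s)\big\|_1 .
\]
\end{lemma}
\begin{proof}
By \eqref{trans},
\[
m_\la(t+s,x')^{-a}\br{\la(s-|x-x'|)}^{-a}\ls L^{-a}+\sum_n\br{\la(s-s_n)}^{-a},
\]
where the sum is over the indices involved in $d$. Take $\Gamma=\{|x'-x|=s\}$ and use $\int_0^\infty\br s^{-3/2}\br{s-b}^{-a}ds\ls\br b^{-a}$.
\end{proof}

\begin{lemma}\label{XY}
If $b\ge0$ and $f$ vanishes on the time interval $(t,t+b)$, then
\[
\|(r_n+b)^\alpha\cG f(t)\|_{11}\ls\sup_{s\ge t}\|f(s)\|_{Y_n}.
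\]
\end{lemma}
\begin{proof}
First let $f$ be supported in the tube $|x-\ell t|\le2$, with $\|\nabla f(s)\|_{p_1}\le1$. Let $\cG_I$ denote the integral defining $\cG$, restricted to $s\in I$. Summing \eqref{disp} over $\la$ gives $\|\cG_{[0,1]}f\|_{11}\ls1$. We claim that
\begin{equation}\label{tube}
\|\cG_{[A,2A]}f\|_{11}\ls A^{-23/22}\qquad(A\ge1).
\end{equation}
For $\la\ge1$ and sources supported in the tube, $\Pi_\la\cG_{[A,2A]}$ has the operator bounds
\[
L^\infty_sL^1\to L^\infty:\ \la^{3/2}A^{-3/2},\qquad L^\infty_sL^2\to L^\infty:\ \la A^{-3/2},\qquad L^\infty_sL^2\to L^2:\ \la^{-1}A .
\]
The first two follow from the kernel bound, since \eqref{trans} supplies an integrable factor $\br{s-s_n}^{-2}$. For the second, we also use that a spherical shell of thickness $h$ meets a ball of radius $2$ in measure $O(h)$. The third is Plancherel's theorem. Interpolation, with weights $2/p_1-1$ on the first bound and $2/11$ on the third, gives the bound $\la^{1/2+1/p_1-4/11}A^{-23/22}$ from $L^\infty_sL^{p_1}$ to $L^{11}$. The exponent of $\la$ is less than $1$, so we may apply this to $\la^{-1}\nabla f$ and sum. For $\la\le1$, the same arguments bound $\Pi_\la\cG_{[A,2A]}f$ by $\la^{1/2}A^{-3/2}$ in $L^\infty$ and by $\la A$ in $L^2$. This proves \eqref{tube}.

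In general, normalize the right-hand side to $1$. Write $f=\sum f_a$ over dyadic $a\ge1$, with $f_a$ supported in $|x-\ell t|\le2a$ and $\|\nabla f_a\|_{p_1}\ls a^{-6/5}$. By scaling,
\[
\|\cG_{[A,2A]}f_a\|_{11}\ls a^{\sigma-6/5}(A/a)^{-23/22}\qquad(A\ge a),
\]
and $\cG_{[0,a]}f_a$ obeys this bound with $A=a$. Each piece is supported in $r\ls A$ and vanishes unless $b\ls A$. Multiply by $A^\alpha$ and sum over dyadic $A\ge a\ge1$.
\end{proof}

\section{Dynamics close to the sum of $N$ solitons}\label{S3}
\subsection{Decomposition of the solution}
Choose a smooth partition of unity $(\chi_n^0)$ on $\R^4$, constant outside a compact set, with $\chi_n^0=1$ near $\ell_n$. Set $\chi_n=\chi^0_n(x/t)$. Then $|\nabla\chi_n|\ls1/r_n$, and
\begin{equation}\label{supp}
r_m\gtrsim t+r_n\ \text{ on }\operatorname{supp}\chi_n\ \ (m\ne n),\qquad r_n\gtrsim t\ \text{ on }\operatorname{supp}(1-\chi_n).
\end{equation}
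In this section, $u\in L^\infty_{\rm loc}L^6$ is a solution with a splitting
\begin{equation}\label{split}
u=\sum_nu_n,\qquad \Box u_n=\chi_nu^3,\qquad \vec u_n\in C_t\cH .
\end{equation}
Thus $\Box u_n=u_n^3+F_n$, where
\begin{equation}\label{F}
F_n=\chi_n(u^2+uu_n+u_n^2)\sum_{m\ne n}u_m-(1-\chi_n)u_n^3 .
\end{equation}
Let $E(f,g)=\int(\frac12|\nabla_yf|^2+\frac12g^2-\frac14f^4)\,dy$. By \eqref{box},
\begin{equation}\label{en}
\cE_n:=E(u_n,Du_n)-E(q_n,0)\quad\text{satisfies}\quad\dot\cE_n=\br{F_n,Du_n}.
\end{equation}

Let either $\rho(t)=1$ or $\rho(t)=(\log t)^{-2\mu}$. Suppose that, in the variable $y_n$, each $(u_n,Du_n)$ is close to $(q_n^{[\rho]},0)$ in $\cH$. The implicit function theorem gives small $C^1$ parameters $\theta=(\theta_n)$ such that
\[
u_n=R_n+\vp_n,\qquad R_n=(q_n)_{\theta_n}^{[\rho]},\qquad \vp_n\perp\cZ_{q_n^{[\rho]}}\ \text{ in }\dot H^1_y .
\]
Set $c(t)=(c_n(t))_n$ with $c_n(t)=c(R_n(t))$, and
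\begin{gather*}
\vec\vp_n=(\vp_n,Du_n),\qquad \ep(t)=|\dot\rho|+\sum_n\|\vec\vp_n\|_\cH,\\
z_{n,j}^\pm=H\big((\rho\vp_n(\rho\,\cdot),\rho^2Du_n(\rho\,\cdot)),\vec\Upsilon_{n,j}^\mp\big).
\end{gather*}

\begin{lemma}[Modulation]\label{mod}
We have $\rho|\dot\theta|+|\dot c|\ls\ep$, and
\begin{gather}
|\rho\dot z_{n,j}^\pm\mp\nu_{n,j}z_{n,j}^\pm|\ls(|\theta|+\ep)\ep+\|F_n\|_2,\label{z}\\
\|\vec\vp_n\|_\cH^2\ls|\cE_n|+|z_n^+|^2+|z_n^-|^2.\label{co}
\end{gather}
With $\varrho=\rho+|y|$, we also have
\begin{equation}\label{Rb}
|\nabla^jR_n|\ls\frac{\rho}{\varrho^{2+j}},\qquad|\nabla^jDR_n|\ls\frac{\ep}{\varrho^{2+j}},\qquad\Big|DR_n-\frac{\dot c_n}{\varrho^{2}}\Big|\ls\frac{\ep\rho}{\varrho^{3}}.
\end{equation}
\end{lemma}
\begin{proof}
Differentiating $\br{\vp,(\Delta\phi_k)(\cdot/\rho)}=0$ gives the first bound, since $\Delta\phi_k\in L^2$ and the $\dot H^1$ Gram matrix of the $\phi_k$ is invertible. Then \eqref{Rb} follows from \eqref{asy}. The equation reads
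\begin{equation}\label{eqphi}
D\vp=Du_n-DR,\qquad D^2u_n=2\beta\cdot\nabla Du_n-\cL_R\vp+3R\vp^2+\vp^3+F.
\end{equation}
Rescale by $\rho$ and pair with $\vec\Upsilon_j^\mp$ using $H$. The operator $\mathcal A$ produces $\pm\nu_jz_j^\pm$. Changing the potential from $R$ to $q^{[\rho]}$ costs $O(|\theta|\ep)$. The term $DR$ costs the same, because $\cL_RDR=0$. The nonlinear terms and the derivative of the rescaling cost $O(\ep^2)$. This proves \eqref{z}. Finally, $(R,0)$ is a critical point of $E$ with $E(R,0)=E(q,0)$, so Taylor's formula and Lemma~\ref{coer} give \eqref{co}.
\end{proof}

The next estimate does not use \eqref{split} or the orthogonality conditions. For any small $\theta$,
\begin{equation}\label{source}
\|\chi_nu^3-R_n^3\|_{Y_n}\ls\big(\rho^{-2}+\|r_*^{3/5}u\|_{p_0}\big)^2\Big(t^{-1}+\Big\|u-\sum_mR_m\Big\|_{\dot H^1}\Big).
\end{equation}
To prove it, put $v=u-R_n$ and note that
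\[
|\nabla(u^3-R_n^3)|+\frac{|u^3-R_n^3|}{r_n}\ls\big(|u|+|R_n|+r_n|\nabla R_n|\big)^2\Big(|\nabla v|+\frac{|v|}{r_n}\Big).
\]
Apply H\"older's and Hardy's inequalities on $\operatorname{supp}\chi_n$. By \eqref{supp}, the other solitons contribute $O(t^{-1})$ to the $L^2$ norm of the last factor there. The term $(1-\chi_n)R_n^3$ is treated in the same way.

\subsection{Nonlinear interactions}
For the rest of this section, we assume on $[T_*,S]$ that
\begin{equation}\label{H}
\|r_*^{3/5}u(t)\|_{p_0}\le\rho^{-2}\log t,\qquad \ep(t)\ls t^{-1/25},
\end{equation}
and that one of the following holds.
\begin{itemize}
\item $S=\infty$, $\rho=1$ and $\theta(t)\to0$.
\item $S<\infty$ and each $\vec\vp_n(S)$ lies in a fixed finite-dimensional subspace of $C_c^\infty\times C_c^\infty$.
\end{itemize}
In the second case, we extend $u_n=R_n+\vp_n$ to $t>S$ in the variable $y_n$ by
\[
R_n(t)=R_n(S),\qquad \vp_n(t)=\chi(t-S)\big(\vp_n(S)+(t-S)Du_n(S)\big).
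\]
In both cases \eqref{duh} applies to $u_n$, so that
\begin{equation}\label{rep}
u_n=R_n+w_n+\cG g_n,\qquad w_n=\cG(R_n^3)-R_n,\qquad g_n=\Box u_n-R_n^3 .
\end{equation}
Set
\[
\cN(t)=\sup_{t\le s\le S}(s/t)^{1/50}\ep(s),\qquad\overline\cN=\cN+t^{-1}\ls t^{-1/25}.
\]
The weight in $\cN$ absorbs powers of $\log s/\log t$. Hence \eqref{source} and Lemma~\ref{XY} give
\begin{equation}\label{Gg}
\|\cG g_n(t)\|_{X_n}\lessapprox\overline\cN(t).
\end{equation}
All constants are independent of $S$.

\begin{lemma}[Far field]\label{far}
{\rm(i)} For $t'\ge t$, $|c(t')-c(t)|\ls t'\cN(t)(\log t)^{-1/2}$.

{\rm(ii)} We have $\|u_n\|_{X_n}\ls\rho^{-1}$ and $|\nabla w_n|\lessapprox r_n^{-3/2}\cN$.

{\rm(iii)} In the region $r_n\gtrsim t$, $|w_n|\ls t^{-1}(\log t)^{-1/18}\cN$.
\end{lemma}
\begin{proof}
Proof of (i). In the variable $y$, $\|u_n(t')-u_n(t)\|_2\le t'\cN(t)$. By Hardy's inequality, $\vp(t)$ and $\vp(t')$ are $O(t\cN(t))$ in $L^2(|y|\le t)$. By \eqref{Rb}, for $|y|\ge1$,
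\[
R(t')-R(t)=(c_n(t')-c_n(t))|y|^{-2}+O(t'\cN(t)|y|^{-3}).
\]
Take the $L^2$ norm over $1\le|y|\le t$.

Proof of (ii). We have $-\Delta_yR=R^3$, and the symbol of $-\Delta_y$ in the variable $x$ is $|\xi|^2-(\ell\cdot\xi)^2$. Integration by parts in $s$ on the Fourier side therefore gives
\begin{equation}\label{ibp}
\Pi_\la w(t)=\sum_\pm\int_0^\infty\frac{e^{\pm is|\nabla|}\Pi_\la}{2|\nabla|(|\nabla|\pm i\ell\cdot\nabla)}D(R^3)(t+s)\,ds .
\end{equation}
By \eqref{Rb}, $\|r^{3/2}\nabla^jD(R^3)\|_1\ls\rho^{-j}\ep$. Lemma~\ref{kernel} with $a=3/2$, applied with $j=0$ and $j=5$, yields
\begin{equation}\label{wl}
|\Pi_\la w|\ls\la^{-1/2}r^{-3/2}\cN\quad(\la\le1),\qquad|\Pi_\la w|\lessapprox\la^{-5/2}r^{-3/2}\cN\quad(\la\ge1).
\end{equation}
The gradient obeys these bounds with an extra factor $\la$, and we sum over $\la$.

Since $\|r^{3/2}R^3\|_1\ls1$, Lemma~\ref{kernel} also gives $|\Pi_\la\cG R^3|\ls\la^{1/2}r^{-3/2}$ for $\la\le1$. The same holds for $\Pi_\la R(t)$, by \eqref{duh} for the traveling wave with profile $R(t)$. Thus $|w|\ls r^{-3/2}$ and $\|w\|_X\ls1$. The bound on $u_n$ follows from \eqref{rep} and \eqref{Gg}.

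Proof of (iii). Let $\Lambda=(\log t)^{1/9}$ and $t'=\Lambda^2t$. By \eqref{wl}, the frequencies $\la>\Lambda/t$ contribute $O(\Lambda^{-1/2}\cN/t)$. For $\la\le\Lambda/t$, the part $s>t'-t$ of \eqref{ibp} is $O((\la/t')^{1/2}\cN)$, whose sum has the same bound.

The remaining part of \eqref{ibp} equals $\Pi_\la\cG b(t)$, where $b(s)=R(\min(s,t'))^3-R(t)^3$ in the variable $y$. By (i),
\[
\|\Pi_\la b(s)\|_1\ls\Big|\int b(s)\Big|+\la\|rb(s)\|_1\ls t'\cN(\log t)^{-1/2}.
\]
By Lemma~\ref{kernel} with $a=0$, these parts sum to $O(\Lambda^4(\log t)^{-1/2}\cN/t)$.
\end{proof}

\begin{lemma}[Interaction and energy]\label{inter}
There are scalar functions $h_n(t)$ with
\begin{gather}
\|r_n^{1/4}(F_n-3h_nR_n^2)\|_2\ls t^{-1.03}\,\overline\cN,\label{F1}\\
h_n=\gamma_n^2t^{-2}(Mc(t))_n+O\big(t^{-3}+t^{-1}(\log t)^{-1/18}\cN\big).\label{F2}
\end{gather}
For $t\le t'\le\min(2t,S)$,
\begin{equation}\label{dE}
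|\cE_n(t')-\cE_n(t)|\ls\frac{|(Mc(t))_n|}{t^2}\sup_{[t,t']}|c_n-c_n(t)|+\frac{\cN(t)^2}{(\log t)^{1/18}}+\frac{\cN(t)}{t^{1.03}} .
\end{equation}
\end{lemma}
\begin{proof}
Let $h_n(t)=\sum_{m\ne n}(R_m+w_m)(t,\ell_nt)$. At $x=\ell_nt$ we have $|y_m|^{-2}=\gamma_n^2t^{-2}M_{nm}$. So \eqref{F2} follows from \eqref{asy} and Lemma~\ref{far}(iii).

By Lemma~\ref{far}, on $\operatorname{supp}\chi_n$,
\[
\Big|\sum_{m\ne n}(R_m+w_m)-h_n\Big|\lessapprox t^{-1}\overline\cN\min(1,r_nt^{-1/2})\le t^{-5/4}\overline\cN r_n^{1/2}.
\]
The last bound also holds for $R_n+w_n$ on $\operatorname{supp}(1-\chi_n)$. By \eqref{Gg}, the $L^{11}$ norm of $\cG g_m$ on $r_m\gtrsim t$ is $\lessapprox t^{-\alpha}\overline\cN$. Insert these bounds in \eqref{F} and use \eqref{prod} and \eqref{supp}. We obtain
\[
\big\|r_n^{1/4}\big(F_n-h_n\chi_n(u^2+uu_n+u_n^2)\big)\big\|_2\lessapprox t^{-\alpha}\overline\cN .
\]
Both $u-R_n$ and $u_n-R_n$ are $O(\overline\cN)$ in $L^4(\operatorname{supp}\chi_n)$. By \eqref{emb},
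\[
\big\|r_n^{1/4}\big(\chi_n(u^2+uu_n+u_n^2)-3R_n^2\big)\big\|_2\lessapprox\overline\cN\ls t^{-1/25}.
\]
Since $|h_n|\ls t^{-1}\overline\cN$, this proves \eqref{F1}.

Now integrate \eqref{en} over $s\in[t,t']$, using \eqref{F1} and \eqref{F2}. By Lemma~\ref{far}(i), we may replace $c(s)$ by $c(t)$ in \eqref{F2}. The main term is then $\gamma_n^2(Mc(t))_n\int s^{-2}\br{3R^2,Du_n}ds$, and
\[
\br{3R^2,Du_n}=\frac d{ds}\Big(4\pi^2(c_n(s)-c_n(t))+3\br{R^2,\vp}\Big)-6\br{R\,DR,\vp}.
\]
Here $|\br{R^2,\vp}|\ls\ep$ and $|\br{R\,DR,\vp}|\ls\ep^2$. An integration by parts gives \eqref{dE}.
\end{proof}

\subsection{Refined equation of the charges}
Fix a smooth $\vartheta$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set
\[
c^{(k)}=\int c(\tau)\big(\tau\vartheta(2^{-k}\tau)\big)''d\tau .
\]
The weight is supported in $[2^k,2^{k+1}]$, has integral $1$, and is bounded in $L^1$.

\begin{lemma}\label{charge}
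Let $q_n$ be resonant and $T=2^k$. Suppose that $[T/2,5T]\subset[T_*,S]$ and $\cN(T/2)\le\rho(T)/T$. Then
\[
c^{(k)}_n-c^{(k+1)}_n=\frac2k\Big((Mc^{(k+1)})_n+O\big(T\cN(T/2)+T^{-1/50}\big)\Big).
\]
\end{lemma}
\begin{proof}
Write $\cN=\cN(T/2)$. Choose $i$ with $\partial_{\theta_i}c(q_\theta)\ne0$ at $\theta=0$, and set
\[
\psi(t,y)=\frac{(\partial_{\theta_i}q_\theta)(y/\rho)}{\rho^2\,\partial_{\theta_i}c(q_\theta)},\qquad\theta=\theta_n(t),\quad\rho=\rho(t).
\]
Then $\cL_R\psi=0$ and $\br{3R^2,\psi}=4\pi^2$. In the estimates below, $\rho$ and $\varrho$ are evaluated at time $T$. By \eqref{asy},
\[
\psi=\varrho^{-2}+O(\rho\varrho^{-3}),\qquad|\nabla\psi|\ls\varrho^{-3},\qquad|D\psi|\ls\cN\varrho^{-3}.
\]
Let $g(\tau)=\tau\vartheta(\tau/T)-\tau\vartheta(\tau/2T)$. Then $|g^{(j)}|\ls T^{1-j}$ and $\int g\tau^{-2}d\tau=\log2$.

We work in the coordinates $(\tau,y)$, where $d\tau\,dy=dt\,dy$. Set $G=g(\tau)\chi(4\gamma y/T)$; on its support, $t\in[T/2,5T]$. Put $\tilde\vp=u_n-R(\tau)$. Then $|\tilde\vp|\le|\vp|+C\cN/\varrho$ by \eqref{Rb}. Testing $\Box u_n=u_n^3+F$ against $\psi(\tau)G$ gives
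\begin{multline*}
\gamma^2\iint(u_n-R(T))\psi(T)\partial_\tau^2G=\gamma^2\iint Du_n\,\partial_\tau\big[(\psi(\tau)-\psi(T))G\big]\\
-\iint\tilde\vp\,\cL_{R(\tau)}(\psi(\tau)G)+\iint(3R(\tau)\tilde\vp^2+\tilde\vp^3)\psi(\tau)G+\iint F\psi(\tau)G .
\end{multline*}
By H\"older's inequality, the first and third terms on the right are $O(T^2\cN^2/\rho)$, hence $O(T\cN)$. The second is $O(T\cN)$ as well, since $\cL_R(\psi G)$ is $O(T^{-3})$ and is supported in $|y|\simeq T$.

In the last term we use \eqref{F1}, \eqref{F2}, $|c(t)-c^{(k+1)}|\ls T\cN$ and
\[
t^{-2}R(t)^2=\tau^{-2}R(\tau)^2+O(T^{-3}\rho^2\varrho^{-3}).
\]
It equals $4\pi^2\gamma^2(\log2)(Mc^{(k+1)})_n+O(T\cN+T^{-1/50})$.

On the left, \eqref{Rb} gives
\[
u_n-R(T)=\tilde\vp+(c_n(\tau)-c_n(T))\varrho^{-2}+O(T\cN\rho\varrho^{-3}).
\]
The first and last terms contribute $O(T\cN)$. Moreover,
\[
\br{\varrho^{-2},\psi(T)\chi(4\gamma y/T)}=2\pi^2\log T+O(\log\log T).
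\]
By Lemma~\ref{far}(i), the left side is thus $2\pi^2\gamma^2(\log T)(c_n^{(k)}-c_n^{(k+1)})+O(T\cN)$. We conclude using $\log T=k\log2$.
\end{proof}

\section{Proof of the existence results}\label{S4}
We treat two cases together.
\begin{itemize}
\item[(A)] Condition \eqref{bal} holds, $\rho=1$ and $\omega(t)=t^{-1-\delta}$, where $0<\delta\le1/50$ is fixed below.
\item[(B)] $q_n=W^{[a_n]}$, $\rho=(\log t)^{-2\mu}$ and $\omega(t)=\rho\,t^{-1}(\log t)^{-1/2}$. Here $M\bc=\mu\bc$, and $\|M\|=\mu$ by the Perron--Frobenius theorem.
\end{itemize}

\begin{proposition}[Uniform estimates]\label{uni}
There is $T_0$ such that, for every $S>T_0$, some solution on $[T_0,S]$ satisfies, uniformly in $S$,
\[
\Big\|\vec u(t)-\sum_n\cS_n(t)q_n^{[\rho(t)]}\Big\|_\cH\ls(\log t)^{-1/4},\qquad\|u(t)\|_6\ls\rho(t)^{-1}.
\]
\end{proposition}

\subsection{Bootstrap setting}
In case (A), a non-resonant soliton may feel a field of size $t^{-2}$. This can create additional unstable modes, which we now define.

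Let $q_n$ be non-resonant, so that $c(q_\theta)=O(|\theta|^2)$ and $\phi_k=O(r^{-3})$. After a linear change of $\theta$, the $\phi_k$ are $L^2$-orthonormal and the Hessian of $c(q_\theta)$ at $0$ is diagonal. Write $\tilde\chi=\chi(y/t)$ and $\phi_k^\theta=\partial_{\theta_k}q_\theta$ at $\theta=\theta_n(t)$. Set
\begin{gather*}
\kappa_k=4\pi^2(M\bc)_n\,\partial^2_{\theta_k}c(q_\theta)|_{\theta=0},\qquad P_k=\br{Du_n-2\beta\cdot\nabla\vp,\phi_k^\theta\tilde\chi},\\
\Theta_k=\br{u_n-q,\phi_k\tilde\chi}+\br{Du_n-2\beta\cdot\nabla(u_n-q),(\beta\cdot y)\phi_k\tilde\chi}.
\end{gather*}
When $\kappa_k>0$, let $s_k^-<0<1<s_k^+$ be the roots of $s(s-1)=\kappa_k$. We fix $\delta$ smaller than all the numbers $|s_k^-|$.

Let $Z(t)$ be the vector, measured in the maximum norm, with components
\[
\frac{z_{n,j}^-}{\omega}\quad\text{(all $n,j$)},\qquad\frac{s_k^+\Theta_k-tP_k}{t\omega}\quad\text{($q_n$ non-resonant, $\kappa_k>0$)}.
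\]
For $|\zeta|\le2$, we choose data for the $u_n$ at time $S$ as follows. The functionals defining the orthogonality conditions and the $z^\pm$ are linearly independent, because $V^+$, $V^-$ and $\ker H$ are independent. We can thus choose $\vec\vp_n(S)$, linearly in $\zeta$, satisfying the orthogonality conditions, with $z^+(S)=0$ and with $z^-(S)/\omega(S)$ given by $\zeta$. We take it in the rescaling by $\rho(S)$ of a fixed finite-dimensional subspace of $C_c^\infty\times C_c^\infty$. This rescaling costs only a power of $\log S$ in \eqref{Gg}, so Section~\ref{S3} still applies.

For each of the remaining components $\zeta_k$, define $\theta_{n,k}(S)$ by
\[
s_k^+\gamma^2\theta_{n,k}(S)-S\br{(Du_n-2\beta\cdot\nabla\vp)(S),\phi_k}=S\omega(S)\zeta_k .
\]
All other components of $\theta(S)$ are zero. Then $\ep(S)\ls\omega(S)$ and $|\theta(S)|\ls S\omega(S)$.

Solve \eqref{wave} backward from $\sum\vec u_n(S)$, and then solve the linear equations in \eqref{split}. For this we use the norm $\|\vec u\|_{\mathcal V}=\|\br x^{3/5}\nabla_{t,x}u\|_{H^1}$, which is finite for our data. By the Hardy and Sobolev inequalities, it controls $\|\br x^{3/5}u\|_p$ for $4\le p<\infty$, and
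\[
\|\br x^{3/5}u^3\|_{H^1}\ls\|u\|_8^2\|\vec u\|_{\mathcal V}.
\]
Energy estimates and a contraction argument therefore give local existence and continuous dependence in $\mathcal V$. The solution continues as long as $\|u\|_8$ stays bounded.

For a large constant $C_0$, the bootstrap estimates are
\begin{equation}\label{boot}
\ep\le C_0\omega,\qquad|\theta|\le(\log t)^{-1/4},\qquad\|r_*^{3/5}u\|_{p_0}\le\rho^{-2}\log t,\qquad|Z|\le1 .
\end{equation}
Let $T_*(\zeta)$ be the infimum of the $t\ge T_0$ such that \eqref{boot} holds on $[t,S]$, with $T_*=S$ if $|Z(S)|\ge1$. Implicit constants do not depend on $C_0$. The notation $o(\cdot)$ refers to $T_0\to\infty$ with $C_0$ fixed, uniformly in $t$, $S$ and $\zeta$. On $[T_*,S]$, assumption \eqref{H} holds and $\cN\le C_0\omega$.

\subsection{Control of the parameters}
In case (A), integration of $\dot\theta$, Lemma~\ref{far}(i) and Lemma~\ref{inter} give
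\begin{equation}\label{A}
\begin{gathered}
|\theta|\ls C_0t\omega,\qquad c(t)-\bc=o(t\omega),\\
\big\|r_n^{1/4}\big(F_n-3\gamma_n^2t^{-2}(M\bc)_nR_n^2\big)\big\|_2=o(\omega/t).
\end{gathered}
\end{equation}
Here we used $c(S)-\bc=O(|\theta(S)|^2)$, which holds since $\theta_n(S)=0$ for resonant $q_n$.

\begin{lemma}\label{nonres}
In case {\rm(A)}, if $q_n$ is non-resonant, then
\begin{equation}\label{euler}
\Theta_k=\gamma^2\theta_{n,k}+o(t\omega),\qquad\dot\Theta_k=P_k+o(\omega),\qquad t^2\dot P_k=\kappa_k\Theta_k+o(t\omega).
\end{equation}
Consequently $Z(S)=\zeta+o(1)$, and $|\theta_n|\ls t\omega$ on $[T_*,S]$.
\end{lemma}
\begin{proof}
Expanding $\br{\cL_q((\beta\cdot y)^2\phi_j),\phi_k}=0$ gives
\[
-2\br{\beta\cdot\nabla\phi_j,(\beta\cdot y)\phi_k}=|\beta|^2\delta_{jk}.
\]
Since $1+|\beta|^2=\gamma^2$, we get $\Theta_k=\gamma^2\theta_{n,k}+O(|\theta|^2+|\theta|/t+\ep\sqrt{\log t})$.

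Next, differentiate $\Theta_k$ using \eqref{eqphi}. The nonlinear terms, $F$ and $D\tilde\chi$ contribute $O(\ep^2+t^{-2})$. Also
\[
\cL_R((\beta\cdot y)\phi_k\tilde\chi)=-2\beta\cdot\nabla(\phi_k\tilde\chi)+O(|\theta|r^{-6}+t^{-4}\mathbf 1_{r\simeq t}).
\]
Thus $\dot\Theta_k=\br{Du_n-2\beta\cdot\nabla\vp,\phi_k\tilde\chi}+o(\omega)=P_k+o(\omega)$.

Since $2\beta\cdot\nabla DR=-\cL_R((\beta\cdot y)DR)$, equation \eqref{eqphi} also gives
\begin{multline*}
\dot P_k=-\br{\vp+(\beta\cdot y)DR,\cL_R(\phi^\theta_k\tilde\chi)}+\br{Du_n-2\beta\cdot\nabla\vp,D(\phi_k^\theta\tilde\chi)}\\
+\br{3R\vp^2+\vp^3+F,\phi_k^\theta\tilde\chi}.
\end{multline*}
We have $\cL_R\phi_k^\theta=0$ and $|\nabla^j\phi^\theta_k|\ls(|\theta|+r^{-1})r^{-2-j}$. So the terms without $F$ are
\[
O\big((|\theta|+t^{-1})\ep/t+\ep^2\sqrt{\log t}\big)=o(\omega/t).
\]
For the term with $F$, use \eqref{A} and $\br{3R^2,\phi_k^\theta}=4\pi^2\partial_{\theta_k}c(q_\theta)$. This proves \eqref{euler}, without using $|Z|\le1$. The choice of the data then gives $Z(S)=\zeta+o(1)$.

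In the variable $\log t$, the pair $(\Theta_k,tP_k)$ solves a constant coefficient system up to $o(t^{-\delta})$. Its eigenvalues are the roots of $s(s-1)=\kappa_k$. The modes whose eigenvalues have nonnegative real part are $O(t^{-\delta})$, by backward integration from $S$. The only other mode is $s_k^+\Theta_k-tP_k$, with eigenvalue $s_k^-$, and it is controlled by $|Z|\le1$.
\end{proof}

\begin{lemma}\label{parB}
In case {\rm(B)}, $|\theta|\ls C_0(\log t)^{-1/2}$ on $[T_*,S]$.
\end{lemma}
\begin{proof}
Here $R_n=W^{[c_n/8]}(y-\xi_n)$ for some center $\xi_n(t)$, and
\[
|\theta|\simeq|c/\rho-\bc|+\sum_n|\xi_n|/\rho,\qquad\theta(S)=0.
\]

\emph{Scales.} Let $\rho_k=\rho(2^k)$ and $d_k=c^{(k)}/\rho_k-\bc$. We have $(1+2\mu/k)\rho_{k+1}/\rho_k=1+O(k^{-2})$. Since $M\bc=\mu\bc$ and $\|M\|=\mu$, Lemma~\ref{charge} gives, in the Euclidean norm,
\[
|d_k|\le(1+Ck^{-2})|d_{k+1}|+CC_0k^{-3/2}.
\]
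Over a bounded number of dyadic time intervals, $c/\rho$ varies by $O(C_0(\log t)^{-1/2})$. We use this at both ends of $[t,S]$ and iterate the inequality in between. It follows that $|c/\rho-\bc|\ls C_0(\log t)^{-1/2}$.

\emph{Centers.} In the variables $(t,x)$, let $e=\frac12|\nabla_{t,x}u_n|^2-\frac14u_n^4$ and
\[
\mathcal J=\int(\partial_tu_n\nabla u_n+\ell e)\,dx,\qquad\Xi=\int(x-\ell t)\chi(y/t)\,e\,dx .
\]
The quantity $\mathcal J$ vanishes for a traveling wave of speed $\ell$, so $|\mathcal J(S)|\ls\omega(S)$. By Lemma~\ref{inter} and $\int R^2\nabla R=0$,
\[
\dot{\mathcal J}=\int F(\nabla u_n+\ell\partial_tu_n)=O(t^{-2.03}).
\]
Next, $\partial_te=\operatorname{div}(\partial_tu_n\nabla u_n)+F\partial_tu_n$, whence
\[
|\dot\Xi+\mathcal J|\ls\int_{|y|\ge t}\big(|\nabla_{t,x}u_n|^2+u_n^4\big)+\int_{|y|\le2t}|y||F\partial_tu_n|\lessapprox t^{-2}.
\]
Thus $|\Xi(t)-\Xi(S)|\ls S\omega(S)+t^{-0.03}\ls t\omega(t)$.

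The energy density of a traveling ground state is even about its center, and has integral $\gamma E(W,0)>0$. Hence $\Xi=\gamma E(W,0)B^{-1}\xi+O(t^{-1/2})$. We conclude that $|\xi|\ls t\omega=\rho(\log t)^{-1/2}$.
\end{proof}

\subsection{End of the proof of Proposition~\ref{uni}}
\textbf{Step 1.} Closing the first three estimates in \eqref{boot}. The bound on $\theta$ is strictly improved by \eqref{A} or Lemma~\ref{parB}. By Lemma~\ref{far}(ii) and \eqref{emb},
\[
\|r_*^{3/5}u\|_{p_0}+\|u\|_6+\|u\|_8\ls\rho^{-1}.
\]
This improves the third bound and excludes blow-up at $T_*$.

The right side of \eqref{z} is $o(\omega)$. Since $z^+(S)=0$, backward integration gives $z^+=o(\omega)$. The last two terms of \eqref{dE} are $o(\omega^2)$. Its first term is:
\begin{itemize}
\item $o(\omega^2)$ in case (A) with $q_n$ resonant, by \eqref{bal} and \eqref{A};
\item $O(\omega^2)$ in case (A) with $q_n$ non-resonant, since $|c_n|\ls|\theta_n|^2\ls t^2\omega^2$;
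\item $O(C_0\omega^2)$ in case (B), by $|c|\ls\rho$ and Lemma~\ref{far}(i).
\end{itemize}
Sum over dyadic intervals and use $|\cE_n(S)|\ls\omega(S)^2$. We find $|\cE_n|\ls C_0\omega^2$. By \eqref{co} and $\dot\rho=o(\omega)$, we get $\ep^2\ls C_0\omega^2$. This improves the first bound if $C_0$, and then $T_0$, are large.

\textbf{Step 2.} The unstable modes. Suppose that $T_*(\zeta)>T_0$ for all $|\zeta|\le2$. By Step 1, $|Z(T_*)|\ge1$. Whenever a component satisfies $|Z_i|=1$, we have $\frac d{dt}Z_i^2<0$. This follows from \eqref{z}, or from \eqref{euler} and $s_k^-+\delta<0$. Hence $T_*$ is continuous in $\zeta$.

The map $\zeta\mapsto-2Z(T_*)/|Z(T_*)|$ is then continuous from the cube $|\zeta|\le2$ to its boundary. On the boundary, $T_*=S$ and the map equals $-\zeta+o(1)$. So it has no fixed point, contradicting Brouwer's theorem. Thus $T_*=T_0$ for some $\zeta$, which proves the proposition.\qed

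\subsection{Passage to the limit}
Let $S\to\infty$ in Proposition~\ref{uni}. By Rellich's theorem and the equation, a subsequence converges in $L^3_{\rm loc}$ of space-time, and weakly in $\cH$ at each time. The limit $u$ satisfies \eqref{wave} and both bounds of the proposition on $[T_0,\infty)$. Since $u^3\in L^\infty_{\rm loc}L^2$, $\vec u$ is continuous in $\cH$. This proves Theorem~\ref{drift} and the sufficiency of \eqref{bal}.

\section{Necessity of the balance condition}\label{S5}
Let $u$ be any solution satisfying \eqref{conv}. We take $\rho=1$ and write $Q_n=q_n(y_n)$. Constants may depend on $u$. We first show that Section~\ref{S3} applies to $u$.

\subsection{Spatial decay}
\begin{lemma}\label{decay}
For $T$ large, $\sup_{t\ge T}\|r_*^{3/5}u(t)\|_{p_0}<\infty$.
\end{lemma}
\begin{proof}
Let $\eta>0$ be small, $b=\sum\chi(y_n/A)Q_n$ and $v=u-b$. Fix $A$ and $T$ so large that $\|v(t)\|_{\dot H^1}\le\eta$ for $t\ge T$. Then $\Box v=v^3+g$, where $g$ is supported in $r_*\ls A$ and
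\[
|g|+|\nabla g|\le C_A(1+|v|)(1+|v|+|\nabla v|).
\]
Since $\nabla\Box v$ is bounded in $L^1$, \eqref{duh} gives $v=\cG(v^3+g)$.

For $a\in\{0,1\}$ and $L<\infty$, let $m_\la$ be as in Lemma~\ref{kernel} with $d=r_*-1$. Set
\[
v_\la=\Pi_\la v,\qquad x_\la=\sup_{t\ge T}\|m_\la^av_\la\|_\infty.
\]
Radial integration gives $\int_\Gamma f^2\le2\|f\|_2\|\nabla f\|_2$ for every sphere $\Gamma$. Hence
\begin{equation}\label{trace}
\int\omega_\Gamma f^2\ls\la^{-1}\|f\|_2\|\nabla f\|_2 .
\end{equation}
We have $\|g\|_1\le C_A$. Applying \eqref{trace} to a cutoff of $1+|v|$, we also get $\|\omega_\Gamma\nabla g\|_1\le C_A\la^{-1/2}$. By Lemma~\ref{kernel}, $g$ contributes at most $C_A\min(\la^2,\la^{a+1/2})$ to $x_\la$.

In $\Pi_\la(v^3)$, only products $v_{\la_1}v_{\la_2}v_{\la_3}$ with $\la_1\le\la_2\le\la_3$ and $\la_3\gtrsim\la$ occur. By \eqref{trace},
\[
\|\omega_\Gamma m_\la^av_{\la_1}v_{\la_2}v_{\la_3}\|_1\ls\max\Big(1,\frac\la{\la_1}\Big)^ax_{\la_1}\cdot\frac\eta{\la_2}\min\Big(1,\frac{\la_2}\la\Big)^{1/2}\cdot\frac\eta{\la_3}.
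\]
Summing over $\la_2$ and $\la_3$, we obtain
\begin{equation}\label{gron}
x_\la\le C_A\min(\la^2,\la^{a+1/2})+C\eta^2\sum_{\la_1}\min\Big(\frac{\la^2}{\la_1^2},\frac{\la^{a+1/2}}{\la_1^{a+1/2}}\Big)x_{\la_1}.
\end{equation}
For $a+1/2<s<2$, the sum maps the sequence $\la^s$ to at most $C_s\la^s$. We take $\eta$ small enough for the five values of $s$ used below.

For $a=0$, Bernstein's inequality gives $x_\la\ls\la$. The remainder in the iteration of \eqref{gron} therefore tends to zero. It follows that $|v_\la|\ls\la^s$ for $s\in\{0.51,\,0.75,\,1.51,\,1.75\}$. For $a=1$, we now know that $x_\la\ls L\la^s$ for $s\in\{1.51,\,1.75\}$. Iterating \eqref{gron} removes the factor $L$. Letting $L\to\infty$, we get
\[
r_*|v_\la|\ls\min(\la^{0.51},\la^{0.75}).
\]
Interpolation with $\|v_\la\|_2\ls\la^{-1}$ gives
\[
\|r_*^{1-2/p_0}v_\la\|_{p_0}^{p_0}\ls\la^{-2}\min(\la^{0.51},\la^{0.75})^{3.9}=\min(\la^{-0.011},\la^{0.925}).
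\]
These norms are summable over $\la$, and $1-2/p_0>3/5$.
\end{proof}

\subsection{Splitting of the solution}
\begin{lemma}\label{spl}
For large $t$, $u$ is bounded in $L^6$ and has a splitting \eqref{split} with $\|\vec u_n(t)-\cS_n(t)q_n\|_\cH\to0$ and $\|F_n(t)\|_2\ls t^{-\alpha}$.
\end{lemma}
\begin{proof}
Let $\eta(t)=t^{-1}+\sup_{s\ge t}\|(u-\sum Q_m)(s)\|_{\dot H^1}$, which tends to $0$. Define
\[
f_n=\chi_nu^3-Q_n^3,\qquad u_n=Q_n+\cG f_n.
\]
By \eqref{source} and Lemmas~\ref{decay} and~\ref{XY}, $\|f_n\|_{Y_n}+\|u_n-Q_n\|_{X_n}\ls\eta$. By \eqref{duh}, $\sum u_n=u$. In particular $u$ is bounded in $L^6$. The bound on $F_n$ follows from \eqref{F}, \eqref{supp} and \eqref{prod}.

It remains to control the energy norm. For large $S$, let $V=\cG(\mathbf 1_{t\le S}f_n)$ and $U=Q_n+V$. Since $f_n\in L^\infty L^2$, $V$ has finite energy and $\vec V(S)=0$. For $t\le S$, Lemma~\ref{XY} gives
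\[
\|V\|_4\ls\|V\|_{X_n}\ls\eta(t),\qquad\|u_n-U\|_{11}\ls\eta(S)\br{S-t}^{-\alpha}.
\]
By \eqref{prod}, $\Box U-U^3=F_n+u_n^3-U^3$ has norm $O(t^{1-\alpha}+\eta(S))$ in $L^1([t,S];L^2)$. Moreover,
\[
E(U,DU)-E(q_n,0)=\tfrac12\|(V,DV)\|_\cH^2+O(\|V\|_4^2).
\]
The energy identity for $U$ thus yields $\sup_{[t,S]}\|\vec V\|_\cH\ls\eta(t)+t^{1-\alpha}$. Letting $S\to\infty$ gives the same bound for $\vec u_n-\cS_nq_n$. Continuity in $\cH$ follows from $\Box u_n\in L^\infty L^2$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{main}}
By Lemma~\ref{spl}, Lemma~\ref{mod} applies, and $\theta$, $\ep$ and $\cE_n$ tend to $0$. We obtain a rate by using the same argument twice. For $0<b<1$, let $\omega$ be one of
\[
\omega_1=t^{-1/25}+b,\qquad\omega_2=t^{-1}(\log t)^{-1/2}+b\,t^{-1/25},
\]
and set $K=\sup_{t\ge T}\ep/\omega$. Below, $o(1)$ refers to $T\to\infty$, uniformly in $b$. Suppose that
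\begin{equation}\label{KK}
K<\infty\qquad\text{and}\qquad|\cE_n|\ls(K+o(1)K^2)\,\omega^2\quad\text{on $[T,\infty)$, for all $n$}.
\end{equation}
Integrate \eqref{z} from $\infty$ for $z^+$ and from $T$ for $z^-$. Since $t^{-\alpha}=o(\omega)$, we get
\[
|z^\pm|\ls o(1)(1+K)\omega+e^{-\nu(t-T)},\qquad\nu=\min\nu_{n,j}.
\]
Then \eqref{co} gives $K^2\ls K+o(1)K^2+C_T$. For a fixed large $T$, this bounds $K$ independently of $b$.

For $\omega_1$, \eqref{KK} follows from \eqref{en} and $\int_t^\infty\|F_n\|_2\ls t^{-1/25}$. Letting $b\to0$ gives $\ep\ls t^{-1/25}$. Hence \eqref{H} holds with $S=\infty$.

For $\omega_2$, $K$ is now finite and $\cN\le K\omega_2$. Summing \eqref{dE} over dyadic intervals and using Lemma~\ref{far}(i) gives \eqref{KK}. Letting $b\to0$, we find
\[
\cN(t)\ls t^{-1}(\log t)^{-1/2}.
\]

Now let $q_n$ be resonant. Since $c^{(k)}\to\bc$, Lemma~\ref{charge} gives
\[
c_n^{(k)}-c_n^{(k+1)}=\frac2k\big((M\bc)_n+o(1)\big)\qquad(k\to\infty).
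\]
The left side is the general term of a convergent series. Therefore $(M\bc)_n=0$.\qed

\subsection{Proof of Corollary~\ref{cor}}
Proof of (i). Here $\bc=0$.

Proof of (ii). Ground states are resonant, and their charges are exactly the nonzero real numbers. We have $\det M=-M_{12}^2$ for $N=2$ and $\det M=2M_{12}M_{13}M_{23}$ for $N=3$, so $M\bc\ne0$. If all the charges have the same sign, no entry of $M\bc$ vanishes.

Proof of (iii). We need a vector in $\ker M$ with no zero entry. For $N=4$, take the momenta $\gamma_n\ell_n=(\pm a,\pm1,0,0)$ with $a>0$. Let $\tau_n$ be the sign of the first coordinate, and let $f(s)=1/(4s(1+s))$. Then
\[
M\tau=\big(f(1)-f(a^2)-f(a^2+1)\big)\tau .
\]
This eigenvalue has positive derivative in $a$ and increases from $-\infty$ to $f(1)$. It vanishes at some $a$, which gives an example with $q_n=\tau_nW$. At this $a$, the other eigenvalues are $2f(1)$, $-2f(a^2)$ and $-2f(a^2+1)$. So $(\bc,a)\mapsto M\bc$ is a submersion at $(\tau,a)$.

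For $N>4$, add $N-4$ distinct momenta with first coordinate zero, each with charge $\epsilon$. At $\epsilon=0$, all $N$ equations $M\bc=0$ hold by symmetry, and the first four do not involve the new momenta. For $n>4$, the $n$-th equation involves only the $n$-th new momentum. Its derivative in the first coordinate of that momentum is
\[
2a\sum_{m\le4}\gamma_n\gamma_m(1-\ell_n\cdot\ell_m)M_{nm}^2>0.
\]
The implicit function theorem gives a solution for small $\epsilon\ne0$.

For collinear speeds and $N=4$, take the rapidities $-1,-s,s,1$ with $0<s<1$, and the charges $-b,-1,1,b$. With $f=\sinh^{-2}$ and $d=f(1-s)-f(1+s)>0$, the equations are $bd=f(2s)$ and $d=bf(2)$. They have a solution $b>0$ when $d^2=f(2s)f(2)$. The difference $d^2-f(2s)f(2)$ tends to $-\infty$ as $s\to0$ and to $+\infty$ as $s\to1$, so such an $s$ exists.\qed

\end{document}
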